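# Simplicity, strict order, and Lascar strong types

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every non-simple NTP₂ theory has SOPₙ for all n. This is sharp: we construct a non-simple NTP₂ theory without the strict order property. The same construction gives a simple theory in which Lascar strong types differ from strong types, and which therefore does not eliminate hyperimaginaries.

## 1. Introduction

Theories are complete and first-order unless stated otherwise, and $\mathfrak M$ is a monster model. A theory has:

- the *strict order property* (SOP) if the instances of some formula contain an infinite strictly increasing chain;
- SOPₙ, for $n\ge3$, if some definable relation $R$ has no directed $n$-cycle, while $R(a_i,a_j)$ holds for all $i<j$ in some infinite sequence;
- TP₂ if there are $\varphi$, $k$ and $(a_{ij})_{i,j<\omega}$ such that each set $\{\varphi(x,a_{ij})\}_j$ is $k$-inconsistent and each set $\{\varphi(x,a_{i,f(i)})\}_i$ is consistent.

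Shelah [Sh90] proved that an unstable theory has IP or SOP, and that a non-simple theory has TP₂ or TP₁. Dmitrieva, Gallinaro and Kamsma [DGK] proved versions of both for thick positive theories, with SOP₁ as the second alternative. They left the role of SOP and the higher SOPₙ open [DGK, Remark 7.4].

For the second dichotomy this was open already in first-order logic. The best known result follows from Chernikov's theorem SOP₂ = SOP₃ [Ch26]: a non-simple NTP₂ theory has SOP₃. Whether the higher SOPₙ hierarchy collapses within NTP₂ was asked in [Ch14]. Whether every NTP₂ theory without SOP is simple is a question going back to [Sh90]. See Mutchnik [Mu] for the history and a conditional result. We settle both questions.

Say that a theory has a *type-definable chain* if there are a partial type $\Pi(y,z)$, with $y$ finite and $z$ possibly infinite, and an indiscernible sequence $(c_t)_{t\in\mathbb Q}$ such that $\Pi(\mathfrak M,c_s)\subsetneq\Pi(\mathfrak M,c_t)$ for $s<t$. Then the relation $\operatorname{tp}(c_0c_1)$ has no directed cycles, so by compactness the theory has SOPₙ for every $n\geq 3$.

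**Theorem A.** *Every non-simple NTP₂ theory has a type-definable chain. Hence, for each $n\ge 3$, a theory is simple if and only if it is NTP₂ and NSOPₙ.*

**Theorem B.** *There is a countable NTP₂ theory that is not simple and does not have SOP.*

The construction behind Theorem B also settles two problems about simple theories. The independence theorem of Kim and Pillay [KP] holds for Lascar strong types, and canonical bases exist as hyperimaginaries [HKP]. It was open whether Lascar strong types in simple theories are just strong types, and whether hyperimaginaries can be eliminated; see [HP] for the first conjecture. The first was known for small theories [Ki] and low theories [Bu, Sha], and both were known for supersimple theories [BPW]. Hrushovski [Hr] gave counterexamples among Robinson theories, which lie outside first-order logic.

**Theorem C.** *There is a countable simple theory with two elements that have the same strong type but different Lascar strong types over $\emptyset$. This theory does not eliminate hyperimaginaries.*

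Section 2 gives the construction, and Sections 3 and 4 prove Theorems C and B. Section 5 is independent of these and proves Theorem A, without using [Ch26]. It also strengthens [DGK, Theorem 1.4] and removes its thickness hypothesis.

## 2. Turning real-valued structures into first-order theories

We record a real-valued structure by discrete labels that approximate it with small errors. This alone does not give quantifier elimination, because the existence of a witness is decided by sharp numerical thresholds. We therefore add unary functions $f_s$, and allow slightly larger errors on tuples made of an element $x$ and some of its values $f_s(x)$. A borderline witness can then gain room by pointing to its parameters through functions that the formula does not mention. Axiom (K2) prevents this from creating new borderline cases.

### 2.1. Type systems

A *type system* assigns to each finite set $I$ a nonempty compact metric space $(S(I),d)$, which is a single point if $|I|\le1$. To each injection $J\to I$ it assigns, functorially, a 1-Lipschitz restriction map $p\mapsto p|J$. We require:

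**(S1)** If $p\in S(I)$ and $q\in S(J)$ agree on $I\cap J$, they have a common extension in $S(I\cup J)$.

**(S2)** If $J\subseteq I$, $p\in S(I)$ and $q\in S(J)$, then $q$ has an extension $p'\in S(I)$ with $d(p,p')\le d(p|J,q)$.

**(S3)** Suppose $p,p^*\in S(J\cup\{u\})$ agree on $J$, and $\lambda\in[0,1]$. Then there is $p_\lambda\in S(J\cup\{u\})$ agreeing with them on $J$ such that $d(p_\lambda,p)\le\lambda$ and
$$d(p_\lambda|K,\alpha)\le(1-\lambda)\,d(p|K,\alpha)+\lambda\, d(p^*|K,\alpha)$$
for all $K\subseteq J\cup\{u\}$ and $\alpha\in S(K)$ for which both distances on the right are less than $1/4$.

For infinite $X$, let $S(X)$ be the inverse limit over the finite subsets of $X$. By compactness, (S1) holds for infinite sets too. For a tuple $\bar a$ of $n$ distinct elements, we identify $S(\bar a)$ with $S(\{1,\dots,n\})$.

**The circle.** Let $\mathbb T=\mathbb R/\mathbb Z$, and let $S(I)$ be $\mathbb T^I$ modulo simultaneous rotation, with
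$$d(p,q)=\max_{i,j}\|(p_i-p_j)-(q_i-q_j)\|.$$
(S1) is clear. For (S2), choose representatives that agree at one point of $J$, and keep the coordinates of $p$ outside $J$. For (S3), move $p_u$ towards $p^*_u$ along a shortest arc. This works because the distance to a point is convex on the open half circle centred at that point.

**Random orders.** Let $S(I)$ be the set of probability distributions on the linear orders of $I$, with the total variation metric. For (S1), sample the order on $I\cap J$, extend it to $I$ and to $J$ by the conditional distributions, and amalgamate the two orders. For (S2), keep the conditional distributions of $p$ given the order on $J$, choosing them arbitrarily where they are undefined. For (S3), take convex combinations. This system comes from the randomization [BK] of a dense linear order.

### 2.2. The class $\mathcal K$

Fix a type system. Put
$$\varepsilon_1=1/10,\qquad \varepsilon_{s+1}=\varepsilon_s^2/20,\qquad\varepsilon_\infty=0.$$
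For $n\ge2$ and $m\ge1$, fix a finite $\varepsilon_m$-net $D_{n,m}$ in $S(\{1,\dots,n\})$. The language has unary functions $f_1,f_2,\dots$ and, for each $n$, $m$ and $\alpha\in D_{n,m}$, an $n$-ary relation written $r_m(\bar x)=\alpha$.

Call $c$ a *child* of $x$ if $c\ne x$ and $c=f_s(x)$ for some $s$. The least such $s$ is its *rank*. A tuple of at least two distinct elements is *headed by $x$* if $x$ is one of its entries and all the other entries are children of $x$.

An *item* is a pair $(m,\bar a)$, where $m\ge1$ and $\bar a$ is a tuple of at least two distinct elements. Our first axiom is:

**(K0)** The child relation has no directed cycles. Every item $(m,\bar a)$ has exactly one *label* $r_m(\bar a)$. No relation holds of a tuple with repeated entries.

In particular, a tuple has at most one head. If $\bar a$ has a head, the *level* $\ell$ of $(m,\bar a)$ is the maximum of $m$ and the ranks of the other entries as children of the head. Otherwise $\ell=\infty$. For $p\in S(Y)$ with $\bar a\subseteq Y$, the *slack* of $p$ at this item is
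$$\varepsilon_m+\varepsilon_\ell-d(p|\bar a,\,r_m(\bar a)).$$
For a single element $c$, let $r_m(c)$ denote the unique point of $S(c)$.

Let $\mathcal K$ be the class of structures $X$, possibly empty, that satisfy (K0) and the following two axioms.

**(K1)** Some $\theta\in S(X)$ has nonnegative slack at every item.

**(K2)** Let $x\in X$ and $s\ge1$, and let $\bar c$ be a nonempty tuple of distinct children of $x$ of rank at most $s$. Then $r_{s+1}(\bar c)$ has an extension in $S(x\bar c)$ whose slack is at least $3\varepsilon_{s+1}$ at every item $(m,\bar a)$ with $m\le s$ and $x\in\bar a\subseteq x\bar c$.

Since $\ell\ge m$, axiom (K1) gives
$$d(\theta|\bar a,\,r_m(\bar a))\le2\varepsilon_m<1/4.\tag{1}$$
Thus $\theta=\theta_X$ is unique, and $\theta_X|\bar a$ depends continuously on the quantifier-free type of $\bar a$.

The class $\mathcal K$ is universally axiomatizable. This is clear for (K0). For fixed $s$, (K2) is a condition on finitely many atomic formulas in $x$. For (K1), use compactness of $S(X)$: the axiom holds if and only if, for every finite $Y\subseteq X$ and every $t$, some $p\in S(Y)$ satisfies
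$$d(p|\bar a,\,r_m(\bar a))\le\varepsilon_m+\varepsilon_{\min(\ell,t)}$$
at all items in $Y$ with $m\le t$. This condition depends on finitely many atomic formulas about $Y$.

Write $\langle A\rangle$ for the substructure generated by $A$. The functions are unary, so $\langle A\cup B\rangle=\langle A\rangle\cup\langle B\rangle$.

**Lemma 2.1 (gluing).** *Let $X=\bigcup_iX_i$, where the $X_i$ belong to $\mathcal K$ and any two intersect in a common substructure. Suppose $\theta\in S(X)$ extends every $\theta_{X_i}$. Then $X$ carries a structure in $\mathcal K$ that extends every $X_i$ and has $\theta_X=\theta$.*

*Proof.* Give each item $(m,\bar a)$ contained in no $X_i$ a label within $\varepsilon_m$ of $\theta|\bar a$. Then (K1) holds. Each directed path, and each instance of (K2), lies inside a single $X_i$. ∎

By (S1), it follows that $\mathcal K$ has disjoint amalgamation, including over the empty structure.

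### 2.3. Quantifier elimination

Let $\bar a$ and $\bar a'$ be tuples of distinct elements, of the same length. Say that $\bar a'$ *$t$-imitates* $\bar a$ if:

- corresponding subtuples have the same labels $r_m$ for all $m\le t$;
- $f_s(a_i)=a_j$ implies $f_s(a'_i)=a'_j$ for all $s\le t$.

**Lemma 2.2.** *Let $u\bar a$ be a tuple of distinct elements of $X\in\mathcal K$, where $u$ is not a child of any entry of $\bar a$. For every $t$ there is $t'$ with the following property. Whenever $\bar a'$ in $X'\in\mathcal K$ $t'$-imitates $\bar a$, there is an extension $X'\cup\{u'\}\in\mathcal K$ in which $u'\bar a'$ $t$-imitates $u\bar a$.*

*Proof.* Let $\bar c$ list the children of $u$ in $\bar a$, and let $e_1,\dots,e_n$ be the other entries. Increase $t$ so that every entry of $\bar c$ has rank at most $t$. We will take $t'>t$, and we identify $u'\bar a'$ with $u\bar a$ as an index set.

*Step 1: functions and copied labels.* Define

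- $f_s(u')=a_j'$ if $s\le t$ and $f_s(u)=a_j$;
- $f_{t+i}(u')=e'_i$ for $1\le i\le n$;
- $f_s(u')=u'$ in all other cases.

Copy from $X$ the labels of all items $(m,\bar y)$ with $m\le t$ and $u\in\bar y\subseteq u\bar a$. This ensures $t$-imitation.

Call a copied item *old* if $\bar y\subseteq u\bar c$, and *new* otherwise. Old items keep their levels. A new item had level $\infty$ in $X$ and now has a finite level $\ell$. From here on, slack is computed using the new levels. So $p=\theta_X|u\bar a$ has nonnegative slack at old items, and slack at least $\varepsilon_\ell$ at new items.

*Step 2: the position of $u'$.* First observe:

> $(*)$ If $q\in S(\bar a)$ and $d(q|\bar c,r_{t+1}(\bar c))\le2\varepsilon_{t+1}$, then $q$ has an extension in $S(u\bar a)$ with slack at least $\varepsilon_{t+1}$ at every old item.

To see this, apply (K2) in $X$ to $u,t,\bar c$, then (S2), then (S1). If $\bar c$ is empty, there are no old items and any extension works. By (1), $(*)$ applies to both $\theta_X|\bar a$ and $\theta_{X'}|\bar a'$.

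Let $p^*$ be the extension of $\theta_X|\bar a$ given by $(*)$. Apply (S3) to $p,p^*$ with a sufficiently small $\lambda>0$. The result has slack $>0$ at old items and slack $>\varepsilon_\ell/2$ at new items.

These are finitely many strict inequalities, and $d(\theta_{X'}|\bar a',\theta_X|\bar a)\le4\varepsilon_{t'}$ by (1). So for large enough $t'$, chosen independently of $X'$, (S2) gives an extension $p'\in S(u'\bar a')$ of $\theta_{X'}|\bar a'$ that satisfies the same inequalities.

Amalgamate $p'$ and $\theta_{X'}$ to get $\theta\in S(X'\cup\{u'\})$. Give every remaining item $(m,\bar y)$ a label within $\varepsilon_m$ of $\theta|\bar y$. Now (K1) holds, and (K0) holds because $u'$ is not a child of anything. Moreover, $p'$ has slack at least $\varepsilon_\ell/2$ at every item headed by $u'$ that is not old.

*Step 3: axiom (K2).* Only $x=u'$ needs checking. For $s\le t$, each instance is identical to an instance for $u$ in $X$, because $t'\geq t+1$.

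Let $s>t$. Take the extension of $\theta_{X'}|\bar a'$ given by $(*)$, and apply (S3) to $p'$ and this extension with $\lambda=\varepsilon_s/4$. Call the result $p''$. At old items its slack is at least
$$\lambda\varepsilon_{t+1}\ge\varepsilon_s^2/4=5\varepsilon_{s+1}.$$
At every other item of level at most $s$ headed by $u'$, its slack is at least $\varepsilon_s/2-\lambda\ge5\varepsilon_{s+1}$.

Now let $\bar b$ be a tuple of distinct children of $u'$ of rank at most $s$. By (1), $p''|\bar b$ is within $2\varepsilon_{s+1}$ of $r_{s+1}(\bar b)$. Applying (S2) to $p''|u'\bar b$ gives the extension required by (K2). ∎

**Theorem 2.3.** *The class $\mathcal K$ has a model completion $T_S$, which is complete and eliminates quantifiers.*

*Proof.* Let $\varphi(x,\bar y)$ be quantifier-free. In the compact space of quantifier-free $\bar y$-types realized in $\mathcal K$, let $P$ be the set of types consistent in $\mathcal K$ with $\exists x\,\varphi$. The set $P$ is closed by compactness. We show that it is open.

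Suppose $X\models\varphi(b,\bar a)$ with $X\in\mathcal K$. Let $Z$ consist of $b$, $\bar a$, and the values of all subterms in $\varphi(b,\bar a)$. For some $t$, every $t$-imitation of $Z$ gives a solution of $\varphi$.

Let $\bar c$ enumerate $Z\cap\langle\bar a\rangle$. By acyclicity, the rest of $Z$ can be listed as $u_1,\dots,u_n$ so that no $u_i$ is a child of an entry of $\bar cu_1\dots u_{i-1}$. Apply Lemma 2.2 $n$ times, choosing the precisions backwards. This gives $t'$ such that every $t'$-imitation of $\bar c$ extends, in a larger member of $\mathcal K$, to a $t$-imitation of $Z$.

Write the entries of $\bar c$ as terms in $\bar a$. There is a quantifier-free formula in $\bar y$ saying that these terms $t'$-imitate $\bar c$ and that each $y_i$ equals the term naming $a_i$. It holds of $\bar a$ and implies membership in $P$. So $P$ is open.

Thus $P$ is defined by a quantifier-free formula $\varphi^*(\bar y)$. By amalgamation, $X\models\varphi^*(\bar a)$ if and only if $\varphi(x,\bar a)$ has a solution in an extension of $X$ in $\mathcal K$. Hence the axioms of $\mathcal K$, together with all the sentences $\forall\bar y\,(\varphi^*\leftrightarrow\exists x\,\varphi)$, axiomatize the existentially closed members of $\mathcal K$. This theory eliminates quantifiers, and it is complete by joint embedding. ∎

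Consequently, if $A$ is a small substructure of $\mathfrak M\models T_S$, then every small extension of $A$ in $\mathcal K$ embeds in $\mathfrak M$ over $A$.

## 3. Proof of Theorem C

Let $S$ be the circle system. Represent $\theta_{\mathfrak M}$ by a function $\theta:\mathfrak M\to\mathbb T$.

**$T_S$ is simple.** Call $A$ and $B$ independent over $C$ if $\langle A\rangle\cap\langle B\rangle\subseteq\langle C\rangle$. Invariance, symmetry, monotonicity, transitivity and finite character are immediate. Local character holds because finitely generated substructures are countable. Extension follows from disjoint amalgamation. By the Kim–Pillay theorem [KP], it remains to prove the independence theorem over a model $M$.

Suppose $a_1\equiv_Ma_2$, each $a_i$ is independent from $b_i$ over $M$, and $b_1,b_2$ are independent over $M$. Put $B_i=\langle Mb_i\rangle$. Take a copy $A$ of $\langle Ma_1\rangle\cong_M\langle Ma_2\rangle$ that meets $B_1\cup B_2$ exactly in $M$. Give $A\cup B_i$ the structure of $\langle Ma_ib_i\rangle$.

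The structures $A\cup B_1$, $A\cup B_2$ and $B_1\cup B_2$ agree on their intersections. Normalize their three maps to $\mathbb T$ so that they vanish at a fixed point of $M$. By uniqueness in (K1), these maps also agree on the intersections. Glue by Lemma 2.1, and embed the result in $\mathfrak M$ over $B_1\cup B_2$. This gives a realization of $\operatorname{tp}(a_1/Mb_1)\cup\operatorname{tp}(a_2/Mb_2)$ that is independent from $b_1b_2$ over $M$.

**Lascar strong types.** The formulas $f_s(x)=x$, for $s\ge1$, determine a complete type $p$. Fix $a\models p$. By gluing, $\theta$ maps the realizations of $p$ onto $\mathbb T$.

Let $E(x,y)$ mean $\theta(x)=\theta(y)$. By (1), this bounded equivalence relation is type-definable over $\emptyset$. So realizations of $p$ with different values of $\theta$ have different Lascar strong types.

**Strong types.** Let $F$ be a $\emptyset$-definable equivalence relation with finitely many classes.

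First, $E$ implies $F$ on $p$. Indeed, suppose $b\ne c$ realize $p$ and $E(b,c)$ holds. Put a copy of the structure $(b,c)$ on each pair $i<j$ in $\omega$, and glue using a constant map to $\mathbb T$. In the resulting sequence every increasing pair has the type of $(b,c)$. Some pair is $F$-equivalent, so $F(b,c)$ holds.

It follows that the sets
$$\{\theta(b):b\models p,\ F(a,b)\}\quad\text{and}\quad\{\theta(b):b\models p,\ \neg F(a,b)\}$$
are disjoint. They cover $\mathbb T$. Both are closed, being continuous images of compact sets of types over $a$. Since $\mathbb T$ is connected, the second is empty. Therefore all realizations of $p$ have the same strong type.

Finally, suppose the hyperimaginary $a/E$ were interdefinable with a sequence of imaginaries. These imaginaries would have bounded orbits, so they would lie in $\operatorname{acl}^{eq}(\emptyset)$. The strong type of $a$ would then determine $a/E$, which is false. ∎

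## 4. Proof of Theorem B

Let $S$ be the system of random orders. Then $\theta=\theta_{\mathfrak M}$ gives a random linear order on each finite subset of $\mathfrak M$, and these are compatible.

We use the following observation twice. Let $(a_j)$ be an infinite indiscernible sequence, and enumerate $A_j=\langle a_j\rangle$ by terms. Then any two of the $A_j$ intersect exactly in the *root* $C$, the substructure formed by the coordinates that do not depend on $j$.

### $T_S$ is not simple

Let $R(x,y)$ say that $x\neq y$ and that the label $r_2(x,y)$ gives the event $x<y$ probability at least $1-2\varepsilon_2$. By (1), $R(x,y)$ implies that this event has $\theta$-probability greater than $2/3$. So $R$ has no directed triangle.

Glue singletons indexed by $\omega$, using the point mass at the usual order. This gives a sequence with $R(a_i,a_j)$ for all $i<j$. Hence $T_S$ has SOP₃, and so it is not simple [Sh96].

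### $T_S$ is NTP₂

The next lemma is a special case of Ben Yaacov's theorem that randomization preserves NIP [BY].

**Lemma 4.1.** *Let $\psi(x,y)$ be a quantifier-free formula in the language $\{<\}$, and let $P(b,c)$ be the $\theta$-probability of $\psi(b,c)$. If $(c_i)_{i<\omega}$ is indiscernible in $\mathfrak M$, then $P(b,c_i)$ cannot alternate between two distinct values.*

*Proof.* Suppose it alternates between $\alpha>\beta$. The number $P(b,c)$ depends only on $\operatorname{tp}(bc)$. So for each $\sigma\in\{\pm1\}^n$, indiscernibility gives $b_\sigma$ such that $P(b_\sigma,c_i)$ is $\alpha$ when $\sigma_i=1$ and $\beta$ otherwise. Averaging over $\sigma$,
$$\mathbb E_\sigma\sum_{i<n}\sigma_iP(b_\sigma,c_i)=n(\alpha-\beta)/2.$$

Fix a linear order on the finitely many elements involved. The vector of truth values $(\psi(b_\sigma,c_i))_{i<n}$ is determined by the order type of $b_\sigma$ and the positions of its entries among those of the $c_i$. So these vectors form a set $V\subseteq\{0,1\}^n$ whose size is bounded by a fixed polynomial in $n$. Hoeffding's inequality and a union bound give
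$$\mathbb E_\sigma\max_{v\in V}\sum_{i<n}\sigma_iv_i=O(\sqrt{n\log n}).$$
Averaging over the order contradicts the previous identity for large $n$. ∎

Suppose $\varphi(x,y)$ has TP₂. Take a witnessing array $(a_{ij})$ whose rows are mutually indiscernible, and take $b$ satisfying every $\varphi(x,a_{i0})$. By Ramsey's theorem and compactness, we may assume that the sequence of rows is indiscernible over $b$. In particular, every path $(a_{i,f(i)})_i$ is an indiscernible sequence.

Let $B=\langle b\rangle$ and $A_{ij}=\langle a_{ij}\rangle$, and let $C$ be the root of row $0$. If a coordinate of $A_{0j}$ lies in $B$, then it equals the corresponding coordinate of $A_{1j}$. By mutual indiscernibility it then lies in $C$. So $B\cap A_{0j}\subseteq C$, and there is a natural bijection
$$g_j:B\cup A_{00}\to B\cup A_{0j}$$
fixing $B\cup C$ pointwise.

Apply Lemma 4.1 to finite parts of $B$ and of the path that alternates between columns $0$ and $j$. It shows that $g_j$ preserves $\theta$.

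Now relabel each $B\cup A_{0j}$ so that $g_j$ is an isomorphism, and keep the original structure on $\bigcup_jA_{0j}$. These structures agree on their intersections and are all compatible with $\theta$. Glue them, and embed the result in $\mathfrak M$ over $\bigcup_jA_{0j}$. By quantifier elimination, the image of $b$ satisfies every $\varphi(x,a_{0j})$. This is a contradiction.

### $T_S$ does not have SOP

Suppose the sets $\varphi(\mathfrak M,a_i)$ increase strictly along an indiscernible sequence $(a_i)_{i<\omega+\omega}$, where $\varphi$ is quantifier-free. By Ramsey's theorem and compactness, there is $b$ such that $\varphi(b,a_i)$ holds exactly when $i\ge\omega$, and each half of the sequence is indiscernible over $b$.

Let $A_i=\langle a_i\rangle$, with root $C$. An automorphism taking the second half to the first fixes $C$, and sends $b$ to some $b'\equiv_Cb$. So $(a_i)_{i<\omega}$ is indiscernible over each of $b$ and $b'$, and we have $\neg\varphi(b,a_0)$ and $\varphi(b',a_0)$.

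Both $\langle bC\rangle$ and $\langle b'C\rangle$ meet $A_0\cup A_1$ exactly in $C$. Identify them with a single structure $B$. We obtain two structures on the set $Y=B\cup A_0\cup A_1$, which agree on $B$ and on $A_0\cup A_1$. Let $\theta^0,\theta^1\in S(Y)$ be their random orders. The natural bijection $g:B\cup A_0\to B\cup A_1$ preserves each of them. Hence it preserves
$$\theta^\lambda=(1-\lambda)\theta^0+\lambda\theta^1\qquad(0\le\lambda\le1).$$

Let $\mathcal X_\lambda$ be the set of structures $X\in\mathcal K$ on $B\cup A_0$ that extend $B$ and $A_0$ and have $\theta_X=\theta^\lambda|(B\cup A_0)$. This set is nonempty by gluing.

All members of $\mathcal X_\lambda$ agree on the truth of $\varphi(b,a_0)$. Otherwise, take $X,X'\in\mathcal X_\lambda$ with the formula true in $X$ and false in $X'$. Glue $X$, $g(X')$ and $A_0\cup A_1$ using $\theta^\lambda$. This realizes $\varphi(x,a_0)\wedge\neg\varphi(x,a_1)$, contrary to assumption.

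Each $\lambda$ therefore has a well-defined truth value, which is false at $0$ and true at $1$. The labellings of $B\cup A_0$ form a compact product of finite sets. The condition $X\in\mathcal X_\lambda$ is closed in the pair $(X,\lambda)$, and $\varphi(b,a_0)$ depends on finitely many labels. So each truth value is taken on a closed subset of $[0,1]$. This contradicts connectedness. ∎

## 5. Proof of Theorem A

### 5.1. A sorting lemma

This lemma is an infinitary version of the swapping argument in Shelah's proof that an unstable NIP theory has SOP.

**Lemma 5.1.** *Let $(e_i)_{i<\omega+\omega}$ be indiscernible, and let $\Sigma(y,z)$ be a partial type with $y$ finite. Let $\Xi$ be a set of formulas such that $\Sigma(b,e)$ fails exactly when $\xi(b,e)$ holds for some $\xi\in\Xi$. Suppose that:*

1. *for some $\xi_0\in\Xi$, there is $b$ satisfying $\xi_0(b,e_i)$ for $i<\omega$ and $\Sigma(b,e_i)$ for $i\ge\omega$;*
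2. *for each $\xi\in\Xi$, no $b$ satisfies $\xi(b,e_{2i})$ and $\Sigma(b,e_{2i+1})$ for all $i<\omega$.*

*Then the theory has a type-definable chain.*

*Proof.* A *word* is a linear order whose points are labelled by $\Sigma$ or by members of $\Xi$. Call a word consistent if some $b$ satisfies its labels along a copy of $(e_i)$ indexed by that order. Consistency depends only on the finite subwords. Call $w$ *good* if $\xi_0^\omega\Sigma^\omega w$ is consistent. The empty word is good by hypothesis 1.

There is a good word $w$ such that $\xi w$ is good for no $\xi\in\Xi$. Suppose not. If $\xi w$ is good, then so is $\Sigma\xi w$. So we can prefix pairs $\Sigma\xi$ transfinitely, taking unions at limit stages. After $(|\Xi|+\aleph_0)^+$ steps, some $\xi$ has been used infinitely often, which contradicts hypothesis 2.

Fix such a $w$, and index the sequence by $\omega+(\mathbb Q\times\omega)+w$, with the middle part ordered lexicographically. Let $\Gamma(y)$ impose $\xi_0$ on the first part and $w$ on the last. For $t\in\mathbb Q$, let $X_t$ be the set defined by
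$$\Gamma(y)\cup\bigcup_{n<\omega}\Sigma(y,e_{t,n}).$$
Let $s<t$. An element of $X_s\setminus X_t$ would show that some $\xi w$ is good, so $X_s\subseteq X_t$. Since $w$ is good, some element of $X_t$ satisfies $\xi_0(y,e_{s,0})$. So the inclusion is strict. ∎

The proof uses only compactness and homogeneity, so it is valid in positive logic.

**Corollary 5.2.** *Every unstable positive theory has IP or a type-definable chain. In particular, it has IP or SOP₃ in the sense of [DGK].*

*Proof.* Take $\varphi$ with the order property along an indiscernible sequence [DGK, Proposition 3.6]. Let $\Sigma=\{\varphi\}$, and let $\Xi$ be the set of negations of $\varphi$. The order property gives hypothesis 1, and NIP gives hypothesis 2.

Given the chain $(c_t)$, choose $\rho\in\operatorname{tp}(c_0c_1)$ with no directed triangle. Then $\varphi_0(x,y)=\rho(y,x)$, $\varphi_1(x,y)=\rho(x,y)$ and $\psi=\rho$ witness SOP₃. ∎

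### 5.2. Forking in NTP₂ theories

From now on, $T$ is first-order and NTP₂, and $M,N$ are models. Write $a\downarrow_MB$ if $\operatorname{tp}(a/MB)$ does not fork over $M$. Write $M\ll N$ if $M\prec N$ and $N$ is $(|M|+|T|)^+$-saturated.

We freely use extension, base monotonicity and left transitivity, which hold in every theory. So does the following:

**(F0)** If $B\downarrow_Mb$ and $\varphi(x,b)$ $k$-divides over $M$, then it $k$-divides over $MB$.

We use two published theorems about NTP₂.

**(F1)** [CK] Forking equals dividing over models. Consequently, if $a\downarrow_MB$, then for every $c$ there is $c'\equiv_{Ma}c$ with $ac'\downarrow_MB$ (*left extension*).

**(F2)** [BC, §2] If $(a_i)$ is $M$-indiscernible and $b\downarrow_Ma_0$, then there is $b'\equiv_{Ma_0}b$ such that $b'\downarrow_M(a_i)_i$ and $(a_i)$ is $Mb'$-indiscernible.

The next lemma is a form of the amalgamation theorems of [BC] and [Si]. Tuples in it may be infinite.

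**Lemma 5.3.** *Suppose $b\downarrow_Mca$, $a'\equiv_Ma$ and $c\downarrow_Ma'$. Then there is $b'\equiv_{Mc}b$ with $b'a'\equiv_Mba$ and $b'\downarrow_Mca'$.*

*Proof.* Put $p(y,c)=\operatorname{tp}(b/Mc)$ and $q(y,a)=\operatorname{tp}(b/Ma)$. Take a global coheir of $\operatorname{tp}(ca/M)$, and let $\rho$ be its restriction to the variables of $a$. Apply (F2) to a Morley sequence of this coheir. It shows that $p(y,u)\cup q(y,v)$ does not fork over $M$ whenever $u\equiv_Mc$ and $v\models\rho|Mu$.

Choose recursively $u_j\equiv_Mc$ with $u_jv_i\equiv_Mca'$ for all $i<j$, and then $v_j\models\rho|Mu_{\le j}v_{<j}$. The choice of $u_j$ is possible because $v_{<j}$ begins an $M$-indiscernible sequence and $c\downarrow_Ma'$. By Ramsey's theorem, we may assume that $(u_jv_j)$ is $M$-indiscernible.

By (F2) again, $p(y,u_1)\cup q(y,v_0)$ does not fork over $M$. Since $u_1v_0\equiv_Mca'$, the lemma follows. ∎

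Fix a formula $\varphi(x,y)$ and an integer $k$. A *row* is a finite or infinite sequence $(b_j)$ such that $\{\varphi(x,b_j)\}_j$ is $k$-inconsistent. An *$n$-array* is a list of $n$ rows, and a *path* picks one term from each row.

A formula $\chi(z,y)$ is *thin* if, for some $h$, no set $\chi(a,\mathfrak M)$ contains a row of length $h$. For example, $\varphi$ is thin. If one instance of a formula contains no row of length $h$, we can make the formula thin by conjoining the condition on $z$ that says so. Hence compactness gives:
$$\varphi(x,b)\text{ $k$-divides over }B\iff\neg\chi(a,b)\text{ for all thin $\chi$ and all $a$ from }B.\tag{2}$$

**Lemma 5.4.** *Let $\chi(z,y)$ be thin. For each $n$, let $W_n$ be a $B$-type-definable set of tuples $(b_1,\dots,b_n)$ for which $\bigwedge_l\chi(z,b_l)$ is consistent, with $W_0\neq\emptyset$. Then there are $n$, tuples $c^1,\dots,c^r\in W_n$, a finite tuple $m$ from $B$, and a thin formula $\chi'$ such that, with $d=(m,c^1,\dots,c^r)$,*
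$$(c^s,b)\in W_{n+1}\text{ for all }s\le r\quad\Longrightarrow\quad\chi'(d,b).$$

*Proof.* Since $\chi$ is NTP₂, there is $n$ such that some $n$-array of infinite rows has all its paths in $W_n$, but no $(n+1)$-array of infinite rows has all its paths in $W_{n+1}$.

By compactness, there are $h$ and a formula $\eta$ over a finite tuple $m$ from $B$ such that $\eta$ holds on $W_{n+1}$, and no $(n+1)$-array with rows of length $h$ has all its paths in $\eta$. Let the $c^s$ be the paths through the first $h$ columns of the $n$-array. Then $\bigwedge_s\eta(c^s,y)$ contains no row of length $h$, so it is an instance of a thin formula. ∎

**Lemma 5.5.** *Suppose $M\ll N$ and $b\downarrow_MNB$. If $\varphi(x,b)$ $k$-divides over $N$, then it $k$-divides over $NB$.*

*Proof.* Otherwise (2) gives a thin $\chi$ and a tuple $a$ from $NB$ with $\chi(a,b)$. Let $W_n$ consist of those $c=(b_1,\dots,b_n)$ for which some $a'\equiv_Ma$ satisfies $\bigwedge_l\chi(a',b_l)$ and $c\downarrow_Ma'$. This set is type-definable over $M$, because $\operatorname{tp}(a'/M)$ is fixed.

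Apply Lemma 5.4. By saturation we may take $d$ in $N$. For each $s$, let $a_s$ witness $c^s\in W_n$. Since $b\downarrow_Mc^sa$, Lemma 5.3 gives $b'\equiv_{Mc^s}b$ with $\chi(a_s,b')$ and $b'\downarrow_Mc^sa_s$. Left transitivity gives $c^sb'\downarrow_Ma_s$. So $(c^s,b')\in W_{n+1}$, and hence $(c^s,b)\in W_{n+1}$.

Thus $\chi'(d,b)$ holds, which contradicts (2) over $N$. ∎

**Lemma 5.6.** *Suppose $M\ll N$, and $(b_i)_{i<\omega}$ is $N$-indiscernible with $b_i\downarrow_MNb_{<i}$ for all $i$. Let $\psi$ be a formula over $N$. If $\{\psi(x,b_i)\}_i$ is consistent, then $\psi(x,b_0)$ does not fork over $N$.*

*Proof.* Enlarge $M$ inside $N$ to contain the parameters of $\psi$, and absorb them into the $b_i$. Suppose $\psi(x,b_0)$ forks over $N$. By (F1) it $k$-divides over $N$ for some $k$. Use rows defined by $\psi$ and $k$. For every $n$ we build an $n$-array of infinite rows, all of whose paths realize $\operatorname{tp}(b_{<n}/N)$. This contradicts NTP₂.

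Let $D$ be such an array, with rows $J_0,\dots,J_{n-1}$. We may assume that the rows are mutually indiscernible over $N$, and that the first column is $b_{<n}$.

For $l=0,\dots,n-1$ in turn, apply (F2) over $M$ to the sequence obtained from $J_l$ by adjoining $NJ_{<l}b_{l+1}\dots b_{n-1}$ to every term. Starting from $b_n$, this produces $b\downarrow_MND$ such that every path of $D$, followed by $b$, realizes $\operatorname{tp}(b_{\le n}/N)$.

By Lemma 5.5, there is an infinite row of realizations of $\operatorname{tp}(b/ND)$. Append it to $D$. ∎

By left transitivity, Lemma 5.6 also applies to the consecutive blocks of any fixed length in such a sequence.

### 5.3. Building a sequence without alternation

Assume now that $T$ is not simple, and fix $\varphi(x,y)$ with the $k$-tree property. Rows and thinness refer to this $\varphi$ and $k$.

Let $\mathbf e=(e_i)_{i<\omega}$ be a sequence of finite tuples, each beginning with an $x$-tuple $a_i$. Call $(M,\mathbf e)$ *admissible* if:

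- $\mathbf e$ is $M$-indiscernible, and $e_i\downarrow_Me_{<i}$ for all $i$;
- there is $b$ such that $\varphi(x,b)$ $k$-divides over $M$ and $\varphi(a_i,b)$ holds for all $i$.

Admissible pairs exist. In a Skolemization of $T$, the tree property and the Erdős–Rado theorem give $a$ and an $a$-indiscernible sequence $(b_i)_{i\le\omega}$ such that $\varphi(a,b_i)$ holds and $\varphi(x,b_i)$ $k$-divides over $b_{<i}$. Let $M$ be the Skolem hull of $b_{<\omega}$. Then $\varphi(x,b_\omega)$ $k$-divides over $M$, and $\operatorname{tp}(b_\omega/Ma)$ is finitely satisfiable in $M$. Back in $T$, let $\mathbf e$ be a coheir Morley sequence in $\operatorname{tp}(a/M)$, and let $b$ realize a coheir extension of $\operatorname{tp}(b_\omega/Ma)$ to $Ma\mathbf e$.

**Lemma 5.7.** *If $(M,\mathbf e)$ is admissible, there is $M^+\succ M$ such that $(M^+,\mathbf e)$ is admissible and $\mathbf e$ is a Morley sequence over $M^+$ of a global $M^+$-invariant type.*

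*Proof.* We build models $M=M_0\prec M_1\prec\cdots$ such that $\mathbf e$ is $M_n$-indiscernible and $M_n\downarrow_M\mathbf e$.

Given $M_n$, choose $e^n$ so that $\mathbf e$ followed by $e^n$ is $M_n$-indiscernible. Then $M_n\downarrow_M\mathbf ee^n$ and $e^n\downarrow_M\mathbf e$, so $M_ne^n\downarrow_M\mathbf e$. Left extension gives a model $M_{n+1}\supseteq M_ne^n$ with $M_{n+1}\downarrow_M\mathbf e$. By Ramsey's theorem and an automorphism over $M_ne^n$, we may assume that $\mathbf e$ is $M_{n+1}$-indiscernible. This preserves non-forking, since $\operatorname{tp}(\mathbf e/M)$ does not change.

Let $M^+=\bigcup_nM_n$, and let $\pi$ be a nonprincipal ultrafilter limit of the types $\operatorname{tp}(e^n/\mathfrak M)$. Then $\pi$ is finitely satisfiable in $M^+$, and $e_i\models\pi|M^+e_{<i}$.

Finally, $M^+\downarrow_M\mathbf e$, so we can move the witness $b$ over $M\mathbf e$ to arrange $M^+\downarrow_Mb$. Now apply (F0). ∎

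**Proposition 5.8.** *Let $(M,\mathbf e)$ be admissible, and let $\chi(z,y)$ be thin, with $z$ the variables of $e_0$. Then there are a thin formula $\chi'$ and an admissible pair $(M^+,(e_id_i)_{i<\omega})$ such that*
$$\{\chi(e_{2i},y)\wedge\neg\chi'(d_{2i+1},y):i<\omega\}\tag{3}$$
*is inconsistent.*

*Proof.* By Lemma 5.7, we may assume that $\mathbf e$ is a Morley sequence over $M$ of a global $M$-invariant type $\pi$. Choose $N\gg M$.

*Step 1: the formula $\chi'$.* For $B\supseteq M$, let $W_n(B)$ consist of those $(b_1,\dots,b_n)$ for which some infinite $\pi$-Morley sequence over $B$ has all its terms satisfying $\bigwedge_l\chi(z,b_l)$. This set is type-definable over $B$.

Apply Lemma 5.4 to the sets $W_n(N)$, obtaining $n$, $d=(m,c^1,\dots,c^r)$ and $\chi'$. By compactness, we can enlarge the finite tuple $m$ from $N$ so that
$$(c^s,b)\in W_{n+1}(Mm)\text{ for all }s\quad\Longrightarrow\quad\chi'(d,b).\tag{4}$$
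This is a property of $\operatorname{tp}(d/M)$. For each $s$, let the sequence $A_s$ witness $c^s\in W_n(N)$.

*Step 2: moving $d$.* For a finite tuple $g$, let $\Psi_g(w)$ be the partial type over $Mg$ that says: for every $s$, there is a $\pi$-Morley sequence $A$ over $Mg$ with $Aw\equiv_MA_sd$.

If $g$ lies in $N$, then $d$ realizes $\Psi_g$. By saturation and invariance, every $\Psi_g$ is consistent. Also $\Psi_{gg'}$ implies $\Psi_g\cup\Psi_{g'}$. So no $\Psi_g$ divides over $M$, and by (F1) the union of the $\Psi_g$ for $g$ in $N$ does not fork over $M$.

Replace $d=(m,c^1,\dots,c^r)$ by a realization of this union with $d\downarrow_MN$. Then (4) still holds. By compactness we can choose new sequences $A_s$ such that $A_s$ is $\pi$-Morley over $N$ and also witnesses $c^s\in W_n(Mm)$. By Ramsey's theorem, we may take each $A_s$ to be $Nd$-indiscernible. Lemma 5.6, applied to blocks of $A_s$, then gives
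$$d\downarrow_NA_s.\tag{5}$$

*Step 3: the sequence.* Build a long sequence with
$$e_i\models\pi|Ne_{<i}d_{<i},\qquad d_i\equiv_Nd,\qquad d_i\downarrow_MNe_{\le i}d_{<i}.$$
By Erdős–Rado, extract an $N$-indiscernible sequence with the same properties. Left transitivity gives $e_id_i\downarrow_MNe_{<i}d_{<i}$. The $e_i$ have the type of $\mathbf e$ over $M$, so after an automorphism they are $\mathbf e$. Hence $(M,(e_id_i))$ is admissible.

*Step 4: no alternation.* Suppose (3) is consistent. By indiscernibility, for every $h$ the formula
$$\neg\chi'(d_0,y)\wedge\chi(e_1,y)\wedge\dots\wedge\chi(e_h,y)$$
is consistent along the consecutive blocks of length $h+1$. By Lemma 5.6, it does not fork over $N$.

So, after an automorphism over $N$ taking $d_0$ to $d$, there are an infinite $\pi$-Morley sequence $A$ over $N$ and a tuple $b\downarrow_NdA$ such that $\neg\chi'(d,b)$ holds and $\chi(e,b)$ holds for every term $e$ of $A$.

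For each $s$ we have $A_s\equiv_NA$. By (5) and Lemma 5.3 over $N$, there is $b'\equiv_{Nd}b$ with $\chi(e,b')$ for every term $e$ of $A_s$. Thus $(c^s,b')\in W_{n+1}(Mm)$, and hence $(c^s,b)\in W_{n+1}(Mm)$. Now (4) gives $\chi'(d,b)$, a contradiction. ∎

### 5.4. Completing the proof

Start with an admissible pair and $\chi_0=\varphi$. Apply Proposition 5.8 repeatedly, obtaining thin formulas $\chi_0,\chi_1,\dots$ and admissible sequences of longer and longer tuples. Their union is an indiscernible sequence $(e_i)$ of countable tuples. Stretch it to length $\omega+\omega$, and put
$$\Xi=\{\chi_j:j<\omega\},\qquad\Sigma=\{\neg\chi_j:j<\omega\}.$$
Hypothesis 2 of Lemma 5.1 holds, because $\chi_j$ cannot alternate with $\neg\chi_{j+1}$.

By compactness, it suffices to check hypothesis 1 at each finite stage, with $\xi_0=\chi_0$. Let $M$ and $b$ witness admissibility at that stage, so that $\chi_0(e_i,b)$ holds for $i<\omega$. Left transitivity gives $e_{\ge\omega}\downarrow_Me_{<\omega}$. So we can move $b$ over $Me_{<\omega}$ to arrange $e_{\ge\omega}\downarrow_Mb$. By (F0), $\varphi(x,b)$ $k$-divides over $Me_{\ge\omega}$. By (2), $\neg\chi_j(e_i,b)$ holds for all $i\ge\omega$ and all $\chi_j$ defined so far.

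Lemma 5.1 now gives a type-definable chain. For the last assertion of Theorem A, recall that simple theories are NTP₂ and NSOPₙ [Sh96]. ∎
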